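\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\sym}{sym}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathbb A}
\newcommand{\Om}{\Omega}
\newcommand{\Omc}{\overline{\Omega}}
\newcommand{\sH}{\mathcal H}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rT}{\mathrm T}

\begin{document}

\title[Minimax and Elasticity]{Minimax and Elasticity: An Exact Reduction;
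Unstable Equilibria of Unloaded Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A method is given for constructing equilibria in three-dimensional
Nonlinear Elasticity that do not minimize the energy. Suppose that the
boundary of an unloaded body can be touched from both sides by balls of
radius $h$. It is shown that, below the energy $\eps_0h^3$, where $\eps_0$
depends only on the material, the problem reduces exactly to a smooth,
proper function of finitely many variables. Mountain-pass and
Lusternik--Schnirelmann arguments then produce classical solutions, with no
convexity, symmetry, or nondegeneracy assumptions. Two applications follow.
A body with a curved handle of radius $h$ has at least $ch^{-1/2}$
traction-free equilibria. A shallow convex cap has an everted stable
equilibrium and an unstable snap-through equilibrium, both injective.
\end{abstract}

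\maketitle

\section{Introduction}

In 2002 Ball~\cite[Problem~9]{Ba02} asked for general methods of proving that
the energy of Nonlinear Elasticity has local minimizers that are not global
minimizers and, beyond these, other equilibrium solutions. Experience
suggests that both are common. A rubber cap that has been turned inside out
will stay that way with no force on it. In order to snap back it must cross
an energy barrier, at the top of which one expects an unstable equilibrium.

The natural tools for finding such a solution are the mountain-pass theorem
and the theories of Morse and of Lusternik \& Schnirelmann. They do not apply
directly. The energy is not differentiable on the Sobolev space in which it
is coercive, while on spaces of smooth functions it provides no compactness.
Nor do the hypotheses of existence theory control critical points: smooth
quasiconvex, and even polyconvex, integrals can have Lipschitz critical
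points that are nowhere $C^1$ \cite{MS03,Sz04}.

Local minimizers have been found by minimizing in homotopy classes of maps
with prescribed boundary values (Post \& Sivaloganathan~\cite{PS97},
Taheri~\cite{Ta05}). Other equilibria have come from symmetry, as in
Antman's everted spherical shells~\cite{An79}, or from perturbation,
continuation, and bifurcation, starting at a known solution
\cite{HS98,Mo03,SS08}. A recent example is the bifurcation obtained by
Hor\'ak \& Kru\v z\'ik~\cite{HK26} from an explicit family of helical
solutions. The closest antecedents of our work are two reductions.
Chillingworth, Marsden, \& Wan~\cite{CMW82} reduce the traction problem for
a fixed body and small loads to a function on $\SO(3)$; their solutions are
close to rigid motions. Mielke~\cite{Mi88} reduces the small-strain
equilibria of an infinite prism to an ordinary differential equation. Many
closed equilibria are known for one-dimensional rod models (see, e.g.,
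\cite{LS96}), but convergence theorems such as \cite{MM08} presuppose the
three-dimensional solutions. We know of no earlier minimax construction of
classical solutions in three-dimensional Nonlinear Elasticity.

We give such a construction here. Consider an unloaded body $\Om\subset\R^3$
with energy
\[
E(y)=\int_\Om W(\nabla y)\,dx,
\]
and suppose that $\partial\Om$ can be touched at each point, from each side,
by a ball of radius $h$. Let $Py$ be the list of the averages of $\nabla y$
over a net of balls whose radius and spacing are comparable to $h$, and define
\[
J(a):=\inf\{E(y):Py=a\}.
\]
We show that there is an $\eps_0>0$, \emph{which depends only on $W$}, such
that $J$ is smooth and proper on the set $\{J<\eps_0h^3\}$. Its critical
points there correspond exactly to the small-strain equilibria with energy
below $\eps_0h^3$, and the correspondence preserves energy, stability, and
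Morse index. Finite-dimensional critical point theory can therefore be used,
and the test families may be arbitrary maps in $W^{1,2}$. The stored energy
need not be quasiconvex or isotropic, and it may take the value $+\infty$.

The uniformity of $\eps_0$ is what makes this useful. A slender body can
undergo large rotations with energy far below $h^3$, and so the sets
$\{J<t\}$ can have a rich topology. We exploit this in two ways.
\begin{enumerate}
\item Any body with a curved handle of radius $h$, e.g., a thin ring of
arbitrary shape, has at least $ch^{-1/2}$ equilibria that are distinct modulo
rigid motions. For each integer $1\le k\le ch^{-1/2}$ it has an unstable
equilibrium whose energy is comparable to $k^2h^4$.
\item Any shallow convex cap, with thickness of order $h$ and rise of order
$\theta$, where $Ch\le\theta\le h^{2/3}$, has three injective equilibria: the
natural state, a stable everted state, and an unstable state at the top of
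the barrier between them.
\end{enumerate}
This answers both parts of Ball's question for the unloaded traction problem
below the stated energy. We do not treat large strains or mixed boundary
conditions, and we do not claim that the solutions in (1) are globally
injective.

Several of our ingredients are borrowed. The reduction is modeled on the use
of broken geodesics in Morse theory \cite[\S16]{Mi63} and on the reduction of
Amann \& Zehnder~\cite{AZ80}. It rests on the rigidity estimate of Friesecke,
James, \& M\"uller~\cite{FJM02}. That a smooth state with small strain can be
shown to be minimizing is an idea found in Zhang~\cite{Zh91} and in Conti,
Dolzmann, Kirchheim, \& M\"uller~\cite{CDKM06}. In order to show that no
equilibrium is lost we expand the energy of each of two states about the
other, as in the uniqueness proofs of John~\cite{Jo72} and Spector \&
Spector~\cite[\S5]{SS21}.

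Section~\ref{sec:prelim} contains our notation and the results we quote, and
Section~\ref{sec:NLE} our hypotheses on the material. The reduction and the
mountain-pass theorem are established in Section~\ref{sec:red}. We then
consider handles in Section~\ref{sec:handle} and caps in
Section~\ref{sec:cap}. A pointwise inequality is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

We write $\M$ for the space of real $3$ by $3$ matrices, with inner product
$F:G$, and set $d(F):=\dist(F,\SO(3))$. Maps that differ by a constant are
identified; thus
\[
\sH:=W^{1,2}(\Om;\R^3)/\R^3,\quad\text{with norm } \|\nabla y\|_2.
\]
The letters $c$ and $C$ denote positive constants that may change from line
to line.

\subsection{Regular Bodies}\label{sec:bodies}

\begin{definition}
A bounded domain $\Om\subset\R^3$ is \emph{$h$-regular} if every point of
$\partial\Om$ lies on the boundary of an open ball of radius $h$ contained in
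$\Om$ and of another contained in $\R^3\setminus\Om$.
\end{definition}

Let $\Om$ be $1$-regular. Near each of its points, $\partial\Om$ is then the
graph of a $C^{1,1}$ function, with absolute bounds on the size of the chart
and on the function. Hence there is an absolute constant $\rho\in(0,1)$ such
that each $x\in\Omc$ has a \emph{cell} $U(x)$,
\[
\Om\cap B_{20\rho}(x)\subset U(x)\subset\Om\cap B_1(x),
\]
that is the image of the unit ball under a bi-Lipschitz map with an absolute
constant.

Choose a maximal set of points $x_1,\dots,x_N$ such that
$B_i:=B_\rho(x_i)\subset\Om$ and $|x_i-x_j|\ge4\rho$ for $i\ne j$. The
interior balls show that each point of $\Omc$ is within $\rho$ of the center
of some ball of radius $\rho$ in $\Om$. Thus the balls $B_{5\rho}(x_i)$ cover
$\Omc$. The cells $U_i:=U(x_i)$ cover $\Om$ with bounded overlap, and
$N\le C|\Om|$.

Let $\zeta_i$ equal one on $B_i$ and be supported in $B_{2\rho}(x_i)$. Let
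$\vartheta_i$ be a partition of unity on $\Omc$, with $\vartheta_i$ supported
in $B_{6\rho}(x_i)$ and $\vartheta_i=\delta_{ij}$ on $B_j$. Both families can
be taken smooth, with absolute bounds on their first two derivatives. Fix a
radial $\psi\in C_c^\infty(B_\rho(0))$ with $\int\psi=1$, set
$\psi_i:=\psi(\cdot-x_i)$, and define
\begin{equation}\label{eq:P}
P_iy:=\int_\Om\psi_i\nabla y\,dx,\qquad Py:=(P_1y,\dots,P_Ny)\in\M^N.
\end{equation}
An integration by parts shows that $P$ is continuous with respect to $L^1$
convergence. It has the right inverse
\begin{equation}\label{eq:S}
(Sb)(x):=\sum_i\zeta_i(x)\,b_i(x-x_i),\qquad
\|\nabla Sb\|_2^2\le C\sum_i|b_i|^2.
\end{equation}
If $P_iw=0$, then any $M\in\M$ equals $-\int\psi_i(\nabla w-M)\,dx$.
Consequently,
\begin{equation}\label{eq:const}
\|\nabla w\|_{L^2(U_i)}\le C\|\nabla w-M\|_{L^2(U_i)}
\quad\text{for all $M\in\M$, if $P_iw=0$.}
\end{equation}
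We shall use the norms
\[
\|G\|_{1/2}:=\max_i\|G\|_{C^{0,1/2}(U_i)},\qquad
\|G\|_*:=\|G\|_2+\|G\|_{1/2}.
\]

\subsection{Geometric Rigidity}

\begin{proposition}[\cite{FJM02,FJM06}]\label{prop:FJM}
Let $U\subset\R^3$ be a bounded Lipschitz domain. There is a constant $C(U)$
such that, for each $y\in W^{1,2}(U;\R^3)$, some $R\in\SO(3)$ satisfies
\[
\int_U|\nabla y-R|^2\,dx\le C(U)\int_Ud(\nabla y)^2\,dx.
\]
The constant is invariant under dilations and can be chosen uniformly for
domains that are uniformly bi-Lipschitz equivalent.
\end{proposition}

Let $\eta_h$ be a standard radial mollifier with compact support in $B_h(0)$.
At points $x$ with $B_h(x)\subset\Om$ define
\[
F_y(x):=(\eta_h*\nabla y)(x),\qquad
e_y(x)^2:=h^{-3}\int_{B_h(x)}d(\nabla y)^2.
\]
Proposition~\ref{prop:FJM} on $B_h(x)$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:moll}
\begin{gathered}
d(F_y(x))+h|\nabla F_y(x)|\le Ce_y(x),\\
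|F_y(x)-F_{y'}(x)|\le Ch^{-3/2}\|\nabla y-\nabla y'\|_2.
\end{gathered}
\end{equation}

\subsection{Two Results on Elliptic Equations}

The first is the Schauder estimate for the natural boundary condition. See
\cite{ADN64} and \cite[Chapter~6]{Mo66}, or use Campanato's method of frozen
coefficients \cite[Chapter~III]{Gi83}. Hypothesis \eqref{eq:half} yields
strong ellipticity and the complementing condition. The estimate is obtained
one chart at a time, which is why its constant does not depend on $\Om$.

\begin{proposition}\label{prop:Sch}
Let $\Om$ be $1$-regular and let $\A$ be a field of symmetric linear maps on
$\M$ with $\|\A\|_{1/2}\le K$. Suppose that
\begin{equation}\label{eq:half}
\int_{\mathcal P}\nabla\phi:\A(x_0)\nabla\phi\,dx
\ge K^{-1}\int_{\mathcal P}|\nabla\phi|^2\,dx
\end{equation}
for every $x_0\in\Omc$, every half-space $\mathcal P$, and every
$\phi\in C_c^\infty(\R^3;\R^3)$. If $\|G\|_{1/2}<\infty$ and $w\in\sH$
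satisfies $\int_\Om(\A\nabla w-G):\nabla\phi\,dx=0$ for all $\phi\in\sH$, then
\[
\|\nabla w\|_{1/2}\le C(K)\big(\|\nabla w\|_2+\|G\|_{1/2}\big).
\]
\end{proposition}

The second is due to \v Sver\'ak; a proof is given by Lewicka, Mahadevan, \&
Pakzad~\cite{LMP17}. It is needed only in Section~\ref{sec:cap}.

\begin{proposition}\label{prop:Sv}
Let $D\subset\R^2$ be a disk and suppose that $w\in W^{2,2}(D)$ satisfies
$\det\nabla^2w\ge c>0$ a.e. Then either $w$ or $-w$ is convex.
\end{proposition}

\section{Nonlinear Elasticity}\label{sec:NLE}

\subsection{The Stored Energy}

\begin{hypothesis}\label{hyp}
The Borel function $W:\M\to[0,\infty]$ satisfies:
\begin{enumerate}
\item $W(I)=0$, and $W(QF)=W(F)$ for all $Q\in\SO(3)$ and $F\in\M$;
\item $W(F)\ge c_0\,d(F)^2$ for some $c_0>0$ and all $F\in\M$; and
\item $W$ is $C^\infty$ on $\{d<r_0\}$ for some $r_0\in(0,1)$.
\end{enumerate}
\end{hypothesis}

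This is assumed throughout. It implies that $DW=0$ on $\SO(3)$ and that
\begin{equation}\label{eq:pos}
D^2W(R)[H,H]\ge2c_0|\sym(R^\rT H)|^2\quad\text{for $R\in\SO(3)$, $H\in\M$.}
\end{equation}

\begin{remark}
Consider any smooth, frame-indifferent stored energy whose reference
configuration is stress free and has a positive-definite elasticity tensor.
After a constant is subtracted, it satisfies Hypothesis~\ref{hyp} if it is
redefined to be $+\infty$ outside a small neighborhood of $\SO(3)$. Our
existence results therefore apply to every such material. The global bound
(2) matters only when we compare with deformations of large strain.
\end{remark}

\subsection{Equilibrium Solutions and Stability}

We set $E(y):=\int_\Om W(\nabla y)\,dx$ for $y\in\sH$. A map $y\in\sH$ with
$\|d(\nabla y)\|_\infty<r_0$ is a \emph{weak solution} if
\[
E'(y)\phi:=\int_\Om DW(\nabla y):\nabla\phi\,dx=0
\quad\text{for all }\phi\in\sH.
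\]
An \emph{equilibrium} is a weak solution $v\in C^1(\Omc;\R^3)\cap
C^\infty(\Om;\R^3)$. It satisfies, pointwise,
\[
\Div DW(\nabla v)=0\ \text{ in }\Om,\qquad
DW(\nabla v)n=0\ \text{ on }\partial\Om,\qquad \det\nabla v>0\ \text{ in }\Omc,
\]
where $n$ is the outward normal. Its Morse index and nullity are those of the
form $E''(v)[w,w]:=\int_\Om D^2W(\nabla v)[\nabla w,\nabla w]\,dx$ on $\sH$.

We call an equilibrium \emph{stable} if it minimizes $E$ among all maps in
$W^{1,2}$ that are sufficiently close to it in $L^1$. We call it
\emph{unstable} if it is not a local minimizer even in $C^1(\Omc;\R^3)$. Two
equilibria are \emph{distinct} if neither is obtained from the other by a
rigid motion.

\section{Reduction to Finitely Many Variables}\label{sec:red}

If $\Om$ is $h$-regular we define $P$ by applying \eqref{eq:P} to the map
$x\mapsto h^{-1}y(hx)$ on $h^{-1}\Om$. For $a\in\M^N$ we set
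\[
J(a):=\inf\{E(y):y\in\sH,\ Py=a\}.
\]
Note that $J(Qa)=J(a)$ for $Q\in\SO(3)$.

\begin{theorem}\label{thm:red}
There are constants $\eps_0,\delta_0,c,C>0$, which depend only on $W$, such
that the following hold for every $h>0$ and every $h$-regular body $\Om$. Let
$\sO:=\{a\in\M^N:J(a)<\eps_0h^3\}$.
\begin{enumerate}
\item[(a)] The set $\sO$ is open, $J\in C^\infty(\sO)$, and $\{J\le t\}$ is
compact for each $t<\eps_0h^3$.
\item[(b)] For $a\in\sO$ the infimum is attained at a unique $T(a)\in\sH$.
The map $T$ is smooth from $\sO$ into $C^{1,1/2}(\Omc;\R^3)/\R^3$, and
\begin{equation}\label{eq:fiber}
E(y)\ge J(a)+c\|\nabla y-\nabla T(a)\|_2^2\quad\text{whenever }Py=a.
\end{equation}
\item[(c)] If $v=T(a)$, and $x$ and $x'$ are joined by a path in $\Omc$ of
length at most $4h$, then
\[
d(\nabla v(x))+|\nabla v(x)-\nabla v(x')|\le C\big(J(a)/h^3\big)^{1/2}.
\]
\item[(d)] The map $T$ is a bijection from the critical points of $J$ in
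$\sO$ onto the weak solutions $y$ with $\|d(\nabla y)\|_\infty\le\delta_0$
and $E(y)<\eps_0h^3$. Each of these is an equilibrium. It is stable if the
critical point is a local minimizer of $J$ and is unstable otherwise. Its
Morse index and nullity equal those of the critical point.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:MP}
Let $v_0$ and $v_1$ be two of the equilibria in Theorem~\ref{thm:red}(d), and
define
\[
\lambda:=\inf_{p}\ \sup_{0\le\tau\le1}E(p(\tau)),
\]
where the infimum is over all continuous paths $p$ in $\sH$ from $v_0$ to
$v_1$. If $E(v_0)<\lambda<\eps_0h^3$, then there is an unstable equilibrium
with energy $\lambda$.
\end{theorem}

\begin{remark}
1.~Both theorems remain true if $\eps_0$ is decreased. 2.~Unlike a local
Lyapunov--Schmidt reduction, Theorem~\ref{thm:red} describes an entire
sublevel set of $E$, and no solution need be known beforehand.
\end{remark}

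\subsection{Proof of the Reduction}

The statement of Theorem~\ref{thm:red} is invariant under dilations, so we
take $h=1$. All constants in this subsection depend only on $W$. We say that
$v$ is \emph{$\delta$-rigid} if there are rotations $R_1,\dots,R_N$ with
\[
\|\nabla v-R_i\|_{C^{0,1/2}(U_i)}\le\delta\quad\text{for every }i.
\]
These rotations may vary by a large amount across the body.

\begin{lemma}\label{lem:conv}
There are $\delta_2,c_2>0$ such that, if $v$ is $\delta_2$-rigid and
$w\in\ker P$, then
\begin{gather}
E(v+w)\ge E(v)+E'(v)w+c_2\|\nabla w\|_2^2,\label{eq:conv}\\
E''(v)[w,w]\ge2c_2\|\nabla w\|_2^2.\label{eq:coer}
\end{gather}
\end{lemma}

\begin{proof}
Let $\delta_1,c_1,C_1$ be given by Lemma~\ref{lem:Taylor} and take
$\delta_2\le\delta_1$. The function
\[
g:=W(\nabla v+\nabla w)-W(\nabla v)-DW(\nabla v):\nabla w
+C_1\delta_2|\nabla w|^2
\]
then satisfies $g\ge c_1d(R_i+\nabla w)^2\ge0$ on $U_i$. Apply
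Proposition~\ref{prop:FJM} to $x\mapsto R_ix+w(x)$ on $U_i$, and then use
\eqref{eq:const}. This gives $\int_{U_i}g\ge c\int_{U_i}|\nabla w|^2$. Since
$g\ge0$ and the cells have bounded overlap, it follows that
$\int_\Om g\ge c\|\nabla w\|_2^2$, with $c$ independent of $\delta_2$. We
obtain \eqref{eq:conv} when $C_1\delta_2\le c/2$.

If $w$ is Lipschitz, \eqref{eq:coer} follows on replacing $w$ by $\tau w$ and
letting $\tau\to0$. Such $w$ are dense in $\ker P$, since $I-SP$ is a
continuous projection onto $\ker P$ that preserves Lipschitz maps.
\end{proof}

Let $X$ be the Banach space of those $w\in\ker P$ with $\|\nabla w\|_*<\infty$.

\begin{lemma}\label{lem:lin}
There is a $\delta_3\in(0,\delta_2]$ with the following property. If $z$ is
$\delta_3$-rigid and $\|G\|_*<\infty$, then there is a unique
$w=:L_zG\in\ker P$ such that
\[
E''(z)[w,\phi]=\int_\Om G:\nabla\phi\,dx\quad\text{for all }\phi\in\ker P.
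\]
Moreover, $\|\nabla w\|_*\le C\|G\|_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:coer} and the Lax--Milgram lemma, $w$ exists, is unique, and
satisfies $\|\nabla w\|_2\le C\|G\|_2$. Set $\A:=D^2W(\nabla z)$ and define
$\Lambda\in\M^N$ by
\[
\sum_i\Lambda_i:b_i=\int_\Om(\A\nabla w-G):\nabla Sb\,dx
\quad\text{for all }b\in\M^N.
\]
Then \eqref{eq:S} yields $\max_i|\Lambda_i|\le C\|G\|_2$. For any
$\phi\in\sH$ we have $\phi-SP\phi\in\ker P$, and therefore
\[
\int_\Om\Big(\A\nabla w-G-\sum_i\psi_i\Lambda_i\Big):\nabla\phi\,dx=0.
\]
The $\psi_i$ have disjoint supports, so
$\|\sum_i\psi_i\Lambda_i\|_{1/2}\le C\|G\|_2$. By \eqref{eq:pos} and Korn's
inequality in a half-space, $D^2W(R)$ satisfies \eqref{eq:half} uniformly in
$R\in\SO(3)$. Hence so does $\A(x_0)$ if $\delta_3$ is small.
Proposition~\ref{prop:Sch} now gives the estimate.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $y\in\sH$ and $\eps:=\|d(\nabla y)\|_2$. Then there is a smooth,
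$C\eps$-rigid map $z$ with $Pz=Py$ and $\|d(\nabla z)\|_2\le C\eps$.
\end{lemma}

\begin{proof}
Set $e_i:=\|d(\nabla y)\|_{L^2(U_i)}$, so that $\sum_ie_i^2\le C\eps^2$. Let
$R_i$ be the rotation given by Proposition~\ref{prop:FJM} on $U_i$, and define
\[
\ell_i(x):=\int_\Om\psi_iy+(P_iy)(x-x_i),\qquad z:=\sum_j\vartheta_j\ell_j.
\]
Since $z=\ell_i$ on $B_i$, we have $Pz=Py$. Also $|P_iy-R_i|\le Ce_i$. The map
$y-\ell_i$ has $\psi_i$-average zero, so Poincar\'e's inequality yields
$\|y-\ell_i\|_{L^2(U_i)}\le Ce_i$.

Write $j\sim i$ if $|x_i-x_j|<12\rho$. In that case $B_j\subset U_i\cap U_j$.
The affine map $\ell_j-\ell_i$ is thus bounded by $C(e_i+e_j)$ in $L^2(B_j)$,
and hence in $C^1(B_1(x_i))$. On $\Om\cap B_{6\rho}(x_i)$ we have
$z-\ell_i=\sum_{j\sim i}\vartheta_j(\ell_j-\ell_i)$, and so
\[
|\nabla z-R_i|+|\nabla^2z|\le C\sum_{j\sim i}e_j\quad\text{there.}
\]
Squaring and summing gives $\|d(\nabla z)\|_2\le C\eps$. Moreover,
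$|\nabla^2z|\le C\eps$ throughout $\Om$. Thus $\nabla z$ is
$C\eps$-Lipschitz on each cell, and $z$ is $C\eps$-rigid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
\emph{Step 1. Minimization on a fiber.} Let $Py=a$ and $E(y)<\eps_0$, where
$\eps_0$ will be decreased finitely many times. Set $\eps:=E(y)^{1/2}$. By
Hypothesis~\ref{hyp}(2) and Lemma~\ref{lem:smooth} there is a $C\eps$-rigid
$z$ with $Pz=a$ and $\|d(\nabla z)\|_2\le C\eps$. Since $DW$ is smooth near
$\SO(3)$ and vanishes on it, $\|DW(\nabla z)\|_*\le C\eps$. For $w\in X$ of
small norm define
\[
\mathcal N(w):=DW(\nabla z+\nabla w)-DW(\nabla z)-D^2W(\nabla z)\nabla w.
\]
Then $\mathcal N(0)=0$ and
\[
\|\mathcal N(w)-\mathcal N(w')\|_*\le
C\big(\|\nabla w\|_*+\|\nabla w'\|_*\big)\|\nabla w-\nabla w'\|_*.
\]
By Lemma~\ref{lem:lin}, the map
$w\mapsto-L_z\big(DW(\nabla z)+\mathcal N(w)\big)$ is a contraction of a
closed ball of radius $C\eps$ in $X$. Let $w$ be its fixed point and set
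$v:=z+w$. Then $v$ is $C\eps$-rigid, $Pv=a$, and
\begin{equation}\label{eq:fibercrit}
E'(v)\phi=0\quad\text{for all }\phi\in\ker P.
\end{equation}
We require that $C\eps_0^{1/2}\le\delta_3/2$. Then \eqref{eq:conv} and
\eqref{eq:fibercrit} show that $v=:T(a)$ is the unique minimizer of $E$ on
$\{Py=a\}$ and that \eqref{eq:fiber} holds. If we repeat the construction
with $y=v$ we find that $T(a)$ is $CJ(a)^{1/2}$-rigid. This gives (c), since
a path of length $4$ can be cut into a bounded number of pieces, each of which
lies in the closure of one cell.

\emph{Step 2. Smoothness and compactness.} Fix $a\in\sO$ and $v=T(a)$. The map
\[
(b,w)\mapsto L_v\big(DW(\nabla v+\nabla Sb+\nabla w)\big)
\]
is smooth from a neighborhood of the origin in $\M^N\times X$ into $X$. It
vanishes at the origin by \eqref{eq:fibercrit}, and its derivative there with
respect to $w$ is the identity. The implicit function theorem yields a smooth
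family $v+Sb+w(b)$ of $\delta_2$-rigid maps that satisfy
\eqref{eq:fibercrit}. By \eqref{eq:conv} each is the unique minimizer of $E$
on $\{Py=a+b\}$. Hence $\sO$ is open, and $T$ and $J=E\circ T$ are smooth.

Suppose that $J(a^k)\le t<\eps_0$. The gradients $\nabla T(a^k)$ are bounded
in $C^{0,1/2}$, so a subsequence converges uniformly to some $\nabla v$ with
$E(v)\le t$. Along it, $a^k\to Pv$, and $J(Pv)\le t$. This completes the proof
of (a) and (b).

\emph{Step 3. Critical points.} Since $PT'(a)b=b$, the space $\sH$ is the
direct sum of $\ker P$ and the range of $T'(a)$. Also
$J'(a)b=E'(v)T'(a)b$, where $v=T(a)$. In view of \eqref{eq:fibercrit}, $a$ is
therefore critical if and only if $v$ is a weak solution. Such a $v$ belongs
to $C^{1,1/2}(\Omc;\R^3)$ and solves a strongly elliptic system, so it is
smooth in $\Om$.

If $a$ is a local minimizer of $J$, then $E(y)\ge J(Py)\ge J(a)=E(v)$ for all
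$y$ close to $v$ in $L^1$. If it is not, then there are $a^k\to a$ with
$E(T(a^k))<E(v)$, and $T(a^k)\to v$ in $C^1$.

Differentiation of \eqref{eq:fibercrit} with respect to $a$ shows that the
two summands of $\sH$ are orthogonal with respect to $E''(v)$. At a critical
point, $J''(a)[b,b]=E''(v)[T'(a)b,T'(a)b]$. The statement on index and
nullity now follows from \eqref{eq:coer}.

\emph{Step 4. No solution is lost.} Fix $\delta_0\le\delta_1$ with
$C_1\delta_0<c_2$. Decrease $\eps_0$ so that (c) implies
$d(\nabla T(a))\le\delta_0$. Let $y$ be a weak solution with
$d(\nabla y)\le\delta_0$ a.e.\ and $E(y)<\eps_0$. Set $v:=T(Py)$ and
$w:=y-v\in\ker P$. Apply Lemma~\ref{lem:Taylor} with $F=\nabla y$ and
$H=-\nabla w$, integrate, and use $E'(y)w=0$. This gives
\[
E(v)\ge E(y)-C_1\delta_0\|\nabla w\|_2^2.
\]
On the other hand, $E(y)\ge E(v)+c_2\|\nabla w\|_2^2$ by \eqref{eq:conv} and
\eqref{eq:fibercrit}. Hence $\nabla w=0$ and $y=T(Py)$.
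\end{proof}

\subsection{The Mountain-Pass Theorem}

We return to general $h$. Let $\Theta_\tau$ be the flow of $-\nabla J$ on
$\sO$. By Theorem~\ref{thm:red}(a) it exists for all $\tau\ge0$. The next
lemma is a version of an argument of Pucci \& Serrin~\cite{PS84}.

\begin{lemma}\label{lem:MP}
Let $a_0$ and $a_1$ be critical points of $J$ in the same component of $\sO$.
Let $\lambda$ be the infimum of those $t$ for which they lie in the same
component of $\{J\le t\}$. If $\lambda>J(a_0)$, then $J$ has a critical point
at level $\lambda$ that is not a local minimizer.
\end{lemma}

\begin{proof}
Note that $\lambda<\eps_0h^3$. A nested intersection of compact connected
sets is connected, so $a_0$ and $a_1$ lie in the same component $Z$ of
$\{J\le\lambda\}$. Let $K$ be the compact set of critical points in $Z$ at
level $\lambda$, and suppose that all of them are local minimizers. Any point
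of $Z$ near $K$ then has value $\lambda$ and is itself a local minimizer. Thus
$K$ is both open and closed in $Z$. Since $a_0\notin K$, it is empty.
Consequently, $\Theta_1(Z)$ is a compact connected subset of $\{J<\lambda\}$
that contains $a_0$ and $a_1$. This contradicts the definition of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MP}]
Let $a_j:=Pv_j$, so that $v_j=T(a_j)$. The map $P$ takes a path from $v_0$ to
$v_1$ on which $E\le t$ to a path from $a_0$ to $a_1$ on which $J\le t$.
Conversely, suppose that $a_0$ and $a_1$ lie in one component of $\{J\le t\}$
and that $t<t'<\eps_0h^3$. They are then joined by a path in the open set
$\{J<t'\}$, which $T$ takes to a path from $v_0$ to $v_1$ on which $E<t'$. The
two definitions of $\lambda$ therefore agree. Now apply Lemma~\ref{lem:MP} and
Theorem~\ref{thm:red}(d).
\end{proof}

\section{Bodies with a Slender Handle}\label{sec:handle}

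Let $\Gamma$ be a smooth, closed, embedded curve, with arclength
parametrization $\gamma:\R/L\mathbb Z\to\R^3$. Let
$\Gamma_0=\gamma([0,\ell])$, $\ell<L$, be an arc that is not a line segment.
Set $\Gamma^h:=\{x:\dist(x,\Gamma)<h\}$. We say that $\Om$ \emph{has a handle
of radius $h$} if $\Om$ is $h$-regular, contains $\Gamma^h$, and coincides
with $\Gamma^h$ within distance $2h$ of $\Gamma_0$. The rest of the body is
arbitrary. For small $h$ the ring $\Om=\Gamma^h$ is an example.

\begin{theorem}\label{thm:handle}
There are constants $h_0,c,C>0$, which depend only on $W$, $\Gamma$, and
$\Gamma_0$, with the following property. Let $\Om$ have a handle of radius
$h\le h_0$, and let $k$ be an integer with $1\le k\le ch^{-1/2}$. Then:
\begin{enumerate}
\item[(a)] There are at least $k$ distinct equilibria with energy in
$[C^{-1}h^4,Ck^2h^4]$. More precisely, either there are infinitely many, or
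there are $k$ unstable ones whose energies are all different.
\item[(b)] There is an unstable equilibrium with energy in
$[C^{-1}k^2h^4,Ck^2h^4]$.
\item[(c)] There is a stable equilibrium with energy in $[C^{-1}h^4,Ch^4]$.
\end{enumerate}
\end{theorem}

\begin{remark}
A symmetry of the body, such as that of a circular ring, can turn one
equilibrium into a continuum. Part (b) shows that, even then, unstable
equilibria occur at $c\log(1/h)$ or more different energies.
\end{remark}

We use singular cohomology with rational coefficients. Let $\sL$ be the space
of continuous loops in $\SO(3)$ based at $I$, and let $\sL_0$ be the component
of the constant loop. Since $\pi_2(\SO(3))=0$ and $\pi_3(\SO(3))=\mathbb Z$,
the space $\sL_0$ is simply connected and $\pi_2(\sL_0)=\mathbb Z$. Represent
a generator by a smooth family $\sigma:S^2\to\sL_0$ of loops, each constant
near its ends, that takes a base point to the constant loop. By the Hurewicz
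theorem there is a class $\xi_0\in H^2(\sL)$ that equals one on $\sigma$.

Let $\mu_k:(S^2)^k\to\sL_0$ be the concatenation of $k$ loops from this
family, parametrized on $[0,1]$. Each of these loops has speed at most $Ck$.
Restriction to the individual factors shows that
$\mu_k^*\xi_0=\omega_1+\dots+\omega_k$, where $\omega_j$ is the generator for
the $j$-th sphere. Hence
\begin{equation}\label{eq:cup}
\mu_k^*\xi_0^k=k!\,\omega_1\cdots\omega_k\ne0.
\end{equation}

We next attach a loop to each $a\in\sO$. Decrease $\eps_0$, if necessary, so
that by \eqref{eq:moll} the matrix $F_{T(a)}(\gamma(s))$ always lies in a
fixed small tubular neighborhood of $\SO(3)$. Let $q_a(s)$ be the nearest
rotation, and define
\[
\Phi(a)(s):=q_a(0)^\rT q_a(s),\qquad \xi:=\Phi^*\xi_0\in H^2(\sO).
\]
The map $\Phi$ is continuous into the $C^1$ loops, and $\Phi(Qa)=\Phi(a)$ for
$Q\in\SO(3)$. Each point of $\Om$ lies in $B_h(\gamma(s))$ for a set of $s$ of
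measure at most $Ch$. Thus $\int e_{T(a)}(\gamma(s))^2\,ds\le Ch^{-2}J(a)$, and
\eqref{eq:moll} gives
\begin{equation}\label{eq:length}
\operatorname{length}\Phi(a)\le C\big(J(a)/h^4\big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:lower}
There is a $c_3>0$ such that, for every $k\ge1$, the class $\xi^k$ vanishes on
$\sO\cap\{J<c_3k^2h^4\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:length} we can choose $c_3$ so that the loops $q=\Phi(a)$ in
question have length less than $2k/3$. Let $m:=\lfloor2k/3\rfloor+1$. Cut each
loop into $m$ arcs on which $s/L+\int_0^s|q'|$ has equal increments. The
cutting points depend continuously on $a$. Each arc has length at most $2$,
which is less than the injectivity radius of $\SO(3)$ in the metric of $\M$.
Replacing the arcs by minimal geodesics, as in \cite[\S16]{Mi63}, shows that
$\Phi$ is homotopic on this set to a map that factors through an open subset
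of $\SO(3)^{m-1}$.

If $m=1$, this map is constant. Otherwise the open subset may be taken to
consist of the points whose consecutive entries, with $I$ adjoined at both
ends, are at distance less than $3$. It is a proper subset of the connected
manifold $\SO(3)^{m-1}$, so none of its components is compact. It therefore
has no cohomology in degrees $3(m-1)$ and higher. Since $2k\ge3(m-1)$, the
result follows.
\end{proof}

\begin{lemma}\label{lem:upper}
There are $c,C_3>0$ such that, if $h$ is small and $1\le k\le ch^{-1/2}$, then
$C_3k^2h^4<\eps_0h^3$ and there is a continuous map
$A_k:(S^2)^k\to\{J\le C_3k^2h^4\}$ whose image contains $P(\id)$ and for which
$A_k^*\xi^k\ne0$. In addition, there is an $a$ with $J(a)\le C_3h^4$ and
$\Phi(a)\notin\sL_0$.
\end{lemma}

\begin{proof}
The tangent $\gamma'$ takes two nonparallel values in $(\tau_0,\ell)$ for some
$\tau_0>0$. We can therefore choose smooth skew-matrix fields $K_1,K_2,K_3$,
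compactly supported in $(\tau_0,\ell)$, for which the vectors
$\int K_j\gamma'\,ds$ form a basis of $\R^3$. Set
$R_b:=\exp(\sum_jb_jK_j)$ for $b\in\R^3$. The map
\[
b\mapsto\int_0^\ell(R_b-I)\gamma'\,ds
\]
is then a diffeomorphism from a neighborhood of $0$ onto a ball $B_{3\tau}(0)$,
for some fixed $\tau\le\tau_0$.

Let $q:[0,1]\to\SO(3)$ be a smooth loop that equals $I$ near its ends and has
speed at most $Ck$. Define $R:\R/L\mathbb Z\to\SO(3)$ by $R(s)=q(s/\tau)$ on
$[0,\tau]$, by $R=R_b$ on $[\tau,\ell]$, and by $R=I$ elsewhere. The first
interval contributes at most $2\tau$ to $|\int(R-I)\gamma'\,ds|$. Hence there
is a choice of $b$, which depends continuously on $q$ and vanishes when
$q\equiv I$, such that
\begin{equation}\label{eq:close}
\int_0^\ell R\gamma'\,ds=\gamma(\ell)-\gamma(0).
\end{equation}
Note that $|R'|\le Ck$. Shrinking $b$ to zero shows that $R$ is homotopic to
$q$, continuously in $q$.

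For $0\le s\le\ell$ and $z\perp\gamma'(s)$ with $|z|<h$, define
\[
y_q(\gamma(s)+z):=\gamma(0)+\int_0^sR\gamma'\,ds'+R(s)z.
\]
Set $y_q(x):=x$ on the rest of $\Om$. The two pieces meet only at the end
disks $s=0$ and $s=\ell$, where they agree by \eqref{eq:close}. On the handle,
\[
\nabla y_q=R(s)+R'(s)z\otimes\nabla s,\qquad|\nabla s|\le2.
\]
Thus $|\nabla y_q-R(s)|\le Ckh$ on a set of volume at most $Ch^2$, and
$\nabla y_q=I$ elsewhere. It follows that
\[
J(Py_q)\le E(y_q)\le C_3k^2h^4,
\]
which is less than $\eps_0h^3$ if $c$ is small.

We also have $|F_{y_q}(\gamma(s))-R(s)|\le Ckh$ for all $s$. By
\eqref{eq:fiber} and \eqref{eq:moll}, replacing $y_q$ by $T(Py_q)$ changes
$F_{y_q}$ by at most $Ckh^{1/2}$. If $c$ is small, the based loop $\Phi(Py_q)$
is therefore uniformly close to $R$, and so it is homotopic to $q$,
continuously in $q$.

Set $A_k(p):=Py_{\mu_k(p)}$. Then $\Phi\circ A_k$ is homotopic to $\mu_k$, and
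\eqref{eq:cup} gives $A_k^*\xi^k\ne0$. At the base point, $y_q=\id$. For the
last statement take $q$ to be a fixed noncontractible loop.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:handle}]
(a). For $1\le j\le k$ define
\[
\lambda_j:=\inf\{t\le\eps_0h^3:\xi^j\ne0\text{ on }\{J<t\}\}.
\]
These numbers are nondecreasing in $j$. Lemmas~\ref{lem:lower} and
\ref{lem:upper} give $c_3j^2h^4\le\lambda_j\le C_3j^2h^4$. Suppose that there
are only finitely many distinct equilibria with energy in
$[c_3h^4,C_3k^2h^4]$. The set $K$ of critical points at level $\lambda_j$ is
then a finite, possibly empty, union of $\SO(3)$-orbits. Thus $\Phi(K)$ is
finite. Small balls in $\sL$ are contractible, so $\xi$ vanishes on some open
neighborhood $V$ of $K$.

The map $\Theta_1$ takes $\{J\le\lambda_j\}$ into $K\cup\{J<\lambda_j\}$. By
compactness there is a $\delta>0$ such that
\[
\Theta_1\big(\{J<\lambda_j+\delta\}\big)\subset V\cup\{J<\lambda_j-\delta\}.
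\]
The class $\xi^j$ vanishes on $\{J<\lambda_j-\delta\}$, and $\xi$ vanishes on
$V$. Hence $\xi^{j+1}$ vanishes on the union of these open sets. Since
$\Theta_1$ is homotopic to the identity of $\sO$, the class $\xi^{j+1}$
vanishes on $\{J<\lambda_j+\delta\}$. Thus $\lambda_{j+1}>\lambda_j$ for $j<k$.

If every point of $K$ were a local minimizer, or if $K$ were empty, we could
choose $V$ so that $J\ge\lambda_j$ on $V$. The union would then be disjoint,
and $\xi^j$ itself would vanish on $\{J<\lambda_j+\delta\}$. This contradicts
the definition of $\lambda_j$. By Theorem~\ref{thm:red}(d), each $\lambda_j$
is therefore the energy of an unstable equilibrium.

(b). Set $\alpha:=c_3k^2h^4$ and $\beta:=C_3k^2h^4$. Let $Z$ be the component
of $\{J\le\beta\}$ that contains $a_0:=P(\id)$. It is compact, is invariant
under the flow, and contains the image of $A_k$. If $Z\cap\{J\ge\alpha\}$
contained no critical point, the flow would carry $Z$ into $\{J<\alpha\}$ in
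finite time. Lemma~\ref{lem:lower} would then give $A_k^*\xi^k=0$, which is
false. So there is a critical point $a_1\in Z$ with $J(a_1)\ge\alpha$. Since
$a_0$ is critical and $J(a_0)=0$, Lemma~\ref{lem:MP} yields an unstable
equilibrium with energy in $[\alpha,\beta]$.

(c). The set where $\Phi\notin\sL_0$ is open and closed in $\sO$. By
Lemma~\ref{lem:upper} and Theorem~\ref{thm:red}(a), $J$ attains its minimum
over this set, and the minimum is at most $C_3h^4$. The length of a
noncontractible loop is bounded below, so \eqref{eq:length} shows that the
minimum is at least $C^{-1}h^4$. Theorem~\ref{thm:red}(d) now applies.
\end{proof}

\section{Shallow Caps}\label{sec:cap}

Let $D\subset\R^2$ be the unit disk, and fix $\varphi\in C^\infty(\R^2)$ with
$\nabla^2\varphi$ positive definite on $\overline D$. For $0<h\le\theta$ define
\[
\begin{gathered}
K_h:=\{x\in\R^3:\dist(x,\overline D\times\{0\})<2h\},\\
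\Psi(x',x_3):=(x',x_3+\theta\varphi(x')),\qquad \Om:=\Psi(K_h).
\end{gathered}
\]
The set $K_h$ is convex and $2h$-regular, and $\Psi$ is $C\theta$-close to the
identity in $C^2$ on a fixed neighborhood of it. Hence $\Om$ is $h$-regular
when $\theta$ is small. Write $f_\tau(x'):=(x',\tau\theta\varphi(x'))$. The
middle surface of the cap is $f_1(D)$, and $B_h(f_1(x'))\subset\Om$ for
$x'\in\overline D$.

Fix $\chi\in C_c^\infty(D)$ with $\chi\ge0$ and $\int\chi=1$. For $y\in\sH$
set $f_y:=(\eta_h*y)\circ f_1$ and
\[
m(y):=\det\Big(\int_D\chi\,\partial_1f_y,\ \int_D\chi\,\partial_2f_y,\
\int_D\chi\,\Delta f_y\Big).
\]
This measures the mean curvature of the deformed cap. It is continuous on
$\sH$ and is invariant under rigid motions, and
$m(\id)=\theta\int\chi\Delta\varphi>0$. We say that $y$ is \emph{everted} if
$m(y)<0$.

\begin{theorem}\label{thm:cap}
There are constants $\theta_0,M_0,C>0$, which depend only on $W$, $\varphi$,
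and $\chi$, such that the following hold when $M_0h\le\theta\le\theta_0$.
\begin{enumerate}
\item[(a)] The cap has a stable, everted equilibrium $v_1$ with
$0<E(v_1)\le C\theta^2h^3$.
\item[(b)] If in addition $\theta\le h^{2/3}$, then the cap also has an
unstable equilibrium $v_2$ with $E(v_1)<E(v_2)\le C\theta^4h$. In this case
both $v_1$ and $v_2$ are injective on $\Omc$.
\end{enumerate}
\end{theorem}

\begin{remark}
The cap is diffeomorphic to a ball, and neither it nor the material is assumed
to have any symmetry. The solution $v_2$ is a mountain pass between $\id$ and
$v_1$.
\end{remark}

The following lemma provides the energy barrier. Its proof is a compactness
argument of the kind used to derive plate and shell theories
\cite{FJM06,LMP17}.

\begin{lemma}\label{lem:sep}
For every $M>0$ there are $\theta_0,M_0>0$ such that, if
$M_0h\le\theta\le\theta_0$ and $\|d(\nabla y)\|_2^2\le M\theta^2h^3$, then
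$m(y)\ne0$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of such maps with $m(y)=0$,
$\theta\to0$, and $h/\theta\to0$; we omit the index. Set $f:=f_y$ and
$e:=e_y\circ f_1$. Each point of $\Om$ lies in $B_h(f_1(x'))$ for a set of
$x'$ of area at most $\pi h^2$. Thus
\begin{equation}\label{eq:e}
\|e\|_{L^\infty(D)}^2\le h^{-3}\|d(\nabla y)\|_2^2,\qquad
\|e\|_{L^2(D)}^2\le\pi h^{-1}\|d(\nabla y)\|_2^2.
\end{equation}
Since $\nabla f=(F_y\circ f_1)\nabla f_1$, it follows from \eqref{eq:moll} and
\eqref{eq:e} that, with norms taken over $D$,
\begin{equation}\label{eq:2d}
\|\nabla^2f\|_2\le C\theta,\qquad
\|\nabla f^\rT\nabla f-I-\theta^2\nabla\varphi\otimes\nabla\varphi\|_2
\le C\theta h.
\end{equation}
By Poincar\'e's inequality, the mean $\bar F$ of $\nabla f$ satisfies
$\bar F^\rT\bar F=I+O(\theta)$. We use its polar decomposition to rotate $y$
so that the third row of $\bar F$ vanishes and the first two rows form a
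symmetric matrix $I+O(\theta)$.

Write $f=(x'+u,\theta w)$, where $u:D\to\R^2$ and $w:D\to\R$. We may assume
that $u$ and $w$ have mean zero. Then $\|\nabla u\|_{W^{1,2}}\le C\theta$,
$\|w\|_{W^{2,2}}\le C$, and the mean of $\nabla u$ is symmetric. By
\eqref{eq:2d},
\begin{equation}\label{eq:metric}
2\sym\nabla u+\nabla u^\rT\nabla u
=\theta^2(\nabla\varphi\otimes\nabla\varphi-\nabla w\otimes\nabla w)+r,
\qquad\|r\|_2\le C\theta h.
\end{equation}
The embedding $W^{1,2}\subset L^4$ gives $\|\sym\nabla u\|_2\le C\theta^2$.
Korn's inequality then gives $\|\nabla u\|_2\le C\theta^2$, and so
\[
\|\nabla u\|_4^2\le C\|\nabla u\|_2\|\nabla u\|_{W^{1,2}}\le C\theta^3.
\]
Along a subsequence, $u/\theta^2\rightharpoonup u_0$ in $W^{1,2}$ and
$w\rightharpoonup w_0$ in $W^{2,2}$, so that $\nabla w\to\nabla w_0$ in $L^4$.
Dividing \eqref{eq:metric} by $\theta^2$ and passing to the limit, we find that
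\[
2\sym\nabla u_0=\nabla\varphi\otimes\nabla\varphi-\nabla w_0\otimes\nabla w_0.
\]
The operator $\operatorname{curl}\operatorname{curl}$ annihilates the left-hand
side and takes $\nabla w_0\otimes\nabla w_0$ to $-2\det\nabla^2w_0$. Hence
$\det\nabla^2w_0=\det\nabla^2\varphi\ge c>0$. By Proposition~\ref{prop:Sv},
either $\Delta w_0\ge2\sqrt c$ a.e.\ or $\Delta w_0\le-2\sqrt c$ a.e. However,
\[
0=\theta^{-1}m(y)=\int_D\chi\Delta w+O(\theta)\to\int_D\chi\Delta w_0,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
We first construct a path to an everted state. For $-1\le\tau\le1$ let
$\nu_\tau$ be the upward unit normal of $f_\tau$, and set
\[
X_\tau(x',s):=f_\tau(x')+s\nu_\tau(x'),\qquad |x'|<2,\quad|s|<4h.
\]
For small $\theta$ the map $X_1$ is a diffeomorphism onto a neighborhood of
$\Omc$. Define $y_\tau:=X_\tau\circ X_1^{-1}$, so that $y_1=\id$. We have
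$\det\nabla y_\tau>0$ and
\[
\nabla X_\tau^\rT\nabla X_\tau=
\operatorname{diag}\big(I+\tau^2\theta^2\nabla\varphi\otimes\nabla\varphi,\,1\big)
+O(\theta h).
\]
Thus $d(\nabla y_\tau)\le C\big((1-\tau^2)\theta^2+\theta h\big)$. Since
$|\Om|\le Ch$, there is a constant $M_1$ such that
\begin{equation}\label{eq:path}
E(y_{-1})\le M_1\theta^2h^3,\qquad\max_\tau E(y_\tau)\le2M_1\theta^4h.
\end{equation}
Also $|\nabla^2y_{-1}|\le C\theta$ and $y_{-1}\circ f_1=f_{-1}$, so that
$|f_{y_{-1}}-f_{-1}|\le C\theta h^2$. After integration by parts,
\[
m(y_{-1})=-\theta\int_D\chi\Delta\varphi+O(\theta h^2)<0.
\]

(a). Set $\beta:=2M_1\theta^2h^3$, which is less than $\eps_0h^3$ for small
$\theta$, and let $a_-:=Py_{-1}$. By \eqref{eq:fiber}, \eqref{eq:path}, and
Hypothesis~\ref{hyp}(2), there is an $M$, independent of $h$ and $\theta$,
such that $\|d(\nabla y)\|_2^2\le M\theta^2h^3$ in each of two cases: when $y$
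lies on the segment from $y_{-1}$ to $T(a_-)$, and when $E(y)<\beta$. Apply
Lemma~\ref{lem:sep} with this $M$. The first case gives $m(T(a_-))<0$. The
second shows that $m\circ T$ does not vanish on $\{J<\beta\}$.

Let $\mathcal C$ be the component of $\{J<\beta\}$ that contains $a_-$. Then
$m\circ T<0$ on $\mathcal C$. The set $\mathcal C\cap\{J\le J(a_-)\}$ is
compact, so $J$ attains its minimum over $\mathcal C$ at some $a_1$. By
Theorem~\ref{thm:red}(d), $v_1:=T(a_1)$ is a stable equilibrium, and it is
everted. It is not a rigid motion, since $m(\id)>0$. Hence $E(v_1)>0$ by
Proposition~\ref{prop:FJM}.

(b). Now $h\le M_0^{-3}$, so we can make $h$ as small as we wish by increasing
$M_0$. Set $\beta':=2M_1\theta^4h$. Then
$\beta\le\beta'\le2M_1h^{11/3}<\eps_0h^3$. The path $\tau\mapsto Py_\tau$ and
the set $\mathcal C$ connect $a_0:=P(\id)$ to $a_1$ within $\{J\le\beta'\}$.
These two points lie in different components of $\{J<\beta\}$, because
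$m\circ T$ has opposite signs at them. Lemma~\ref{lem:MP} therefore yields an
unstable equilibrium $v_2$ with $E(v_1)<\beta\le E(v_2)\le\beta'$.

Finally, let $v$ be $v_1$ or $v_2$. Set
$\kappa:=(E(v)/h^3)^{1/2}\le Ch^{1/3}$ and $G:=F_v\circ f_1$. By
\eqref{eq:moll} and \eqref{eq:e},
\[
\|\nabla G\|_{L^2(D)}\le C\kappa,\qquad
\|\nabla G\|_{L^\infty(D)}\le C\kappa/h.
\]
Thus $\|\nabla G\|_{L^{5/2}(D)}\le C\kappa h^{-1/5}$, and Morrey's inequality
shows that the oscillation of $G$ is at most $Ch^{2/15}$. Each point of $\Omc$
is joined to $f_1(\overline D)$ by a path in $\Omc$ of length at most $4h$.
Theorem~\ref{thm:red}(c) then yields a single rotation $Q$ with
$|\nabla v-Q|\le Ch^{2/15}$ on $\Omc$. For small $h$ it follows that
$|\nabla(v\circ\Psi)-Q|\le\frac12$ on the convex set $\overline{K_h}$. Hence
$v\circ\Psi$ is injective, and so is $v$.
\end{proof}

\appendix

\section{A Consequence of Taylor's Theorem}

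\begin{lemma}\label{lem:Taylor}
Let $W$ satisfy Hypothesis~\ref{hyp}. There are $\delta_1,c_1,C_1>0$ such
that, if $R\in\SO(3)$ and $|F-R|\le\delta\le\delta_1$, then for every $H\in\M$
\[
W(F+H)\ge W(F)+DW(F):H+c_1\,d(R+H)^2-C_1\delta|H|^2.
\]
\end{lemma}

\begin{proof}
Set $\delta_1:=r_0/4$ and $c_1:=c_0/2$. Suppose first that $|H|\le r_0/4$. On
the ball of radius $r_0/2$ about $R$ the function $D^2W$ is Lipschitz,
uniformly in $R$. Since $W(R)=0$ and $DW(R)=0$,
\[
\begin{aligned}
W(F+H)-W(F)-DW(F):H&=\int_0^1(1-\tau)D^2W(F+\tau H)[H,H]\,d\tau\\
&\ge W(R+H)-C\delta|H|^2.
\end{aligned}
\]
The result then follows from Hypothesis~\ref{hyp}(2).

If instead $|H|>r_0/4$, we use
\[
W(F+H)\ge c_0\,d(F+H)^2\ge c_1\,d(R+H)^2-c_0\delta^2,
\]
together with $W(F)\le C\delta^2$ and $|DW(F):H|\le C\delta|H|$. Each of the
three error terms is at most $C\delta|H|^2$.
\end{proof}

\begin{thebibliography}{99}

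\bibitem{ADN64} S. Agmon, A. Douglis, and L. Nirenberg, Estimates near the
boundary for solutions of elliptic partial differential equations satisfying
general boundary conditions II, Comm. Pure Appl. Math. 17 (1964), 35--92.

\bibitem{AZ80} H. Amann and E. Zehnder, Nontrivial solutions for a class of
nonresonance problems and applications to nonlinear differential equations,
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 7 (1980), 539--603.

\bibitem{An79} S. S. Antman, The eversion of thick spherical shells, Arch.
Rational Mech. Anal. 70 (1979), 113--123.

\bibitem{Ba02} J. M. Ball, Some open problems in elasticity, in: Geometry,
Mechanics, and Dynamics, Springer, New York, 2002, 3--59.

\bibitem{CMW82} D. R. J. Chillingworth, J. E. Marsden, and Y. H. Wan, Symmetry
and bifurcation in three-dimensional elasticity I, Arch. Rational Mech. Anal.
80 (1982), 295--331.

\bibitem{CDKM06} S. Conti, G. Dolzmann, B. Kirchheim, and S. M\"uller,
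Sufficient conditions for the validity of the Cauchy--Born rule close to
$\SO(n)$, J. Eur. Math. Soc. 8 (2006), 515--530.

\bibitem{FJM02} G. Friesecke, R. D. James, and S. M\"uller, A theorem on
geometric rigidity and the derivation of nonlinear plate theory from
three-dimensional elasticity, Comm. Pure Appl. Math. 55 (2002), 1461--1506.

\bibitem{FJM06} G. Friesecke, R. D. James, and S. M\"uller, A hierarchy of
plate models derived from nonlinear elasticity by Gamma-convergence, Arch.
Ration. Mech. Anal. 180 (2006), 183--236.

\bibitem{Gi83} M. Giaquinta, Multiple Integrals in the Calculus of Variations
and Nonlinear Elliptic Systems, Princeton Univ. Press, 1983.

\bibitem{HS98} T. J. Healey and H. C. Simpson, Global continuation in
nonlinear elasticity, Arch. Rational Mech. Anal. 143 (1998), 1--28.

\bibitem{HK26} M. Hor\'ak and M. Kru\v z\'ik, Non-uniqueness of smooth
equilibria for the pure displacement problem of strictly polyconvex elasticity
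on a ball, arXiv:2612.37925.

\bibitem{Jo72} F. John, Uniqueness of non-linear elastic equilibrium for
prescribed boundary displacements and sufficiently small strains, Comm. Pure
Appl. Math. 25 (1972), 617--634.

\bibitem{LS96} J. Langer and D. A. Singer, Lagrangian aspects of the Kirchhoff
elastic rod, SIAM Rev. 38 (1996), 605--618.

\bibitem{LMP17} M. Lewicka, L. Mahadevan, and M. R. Pakzad, The
Monge--Amp\`ere constraint: matching of isometries, density and regularity,
and elastic theories of shallow shells, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire 34 (2017), 45--67.

\bibitem{Mi88} A. Mielke, Saint-Venant's problem and semi-inverse solutions in
nonlinear elasticity, Arch. Rational Mech. Anal. 102 (1988), 205--229.

\bibitem{Mi63} J. Milnor, Morse Theory, Princeton Univ. Press, 1963.

\bibitem{Mo03} R. Monneau, Justification of the nonlinear Kirchhoff--Love
theory of plates as the application of a new singular inverse method, Arch.
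Ration. Mech. Anal. 169 (2003), 1--34.

\bibitem{MM08} M. G. Mora and S. M\"uller, Convergence of equilibria of
three-dimensional thin elastic beams, Proc. Roy. Soc. Edinburgh Sect. A 138
(2008), 873--896.

\bibitem{Mo66} C. B. Morrey, Jr., Multiple Integrals in the Calculus of
Variations, Springer, New York, 1966.

\bibitem{MS03} S. M\"uller and V. \v Sver\'ak, Convex integration for Lipschitz
mappings and counterexamples to regularity, Ann. of Math. (2) 157 (2003),
715--742.

\bibitem{PS97} K. D. E. Post and J. Sivaloganathan, On homotopy conditions and
the existence of multiple equilibria in finite elasticity, Proc. Roy. Soc.
Edinburgh Sect. A 127 (1997), 595--614.

\bibitem{PS84} P. Pucci and J. Serrin, Extensions of the mountain pass theorem,
J. Funct. Anal. 59 (1984), 185--210.

\bibitem{SS08} H. C. Simpson and S. J. Spector, On bifurcation in finite
elasticity: buckling of a rectangular rod, J. Elasticity 92 (2008), 277--326.

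\bibitem{SS21} D. E. Spector and S. J. Spector, BMO and elasticity: Korn's
inequality; local uniqueness in tension, J. Elasticity 143 (2021), 85--109.

\bibitem{Sz04} L. Sz\'ekelyhidi, Jr., The regularity of critical points of
polyconvex functionals, Arch. Ration. Mech. Anal. 172 (2004), 133--152.

\bibitem{Ta05} A. Taheri, Local minimizers and quasiconvexity: the impact of
topology, Arch. Ration. Mech. Anal. 176 (2005), 363--414.

\bibitem{Zh91} K. Zhang, Energy minimizers in nonlinear elastostatics and the
implicit function theorem, Arch. Rational Mech. Anal. 114 (1991), 95--117.

\end{thebibliography}

\end{document}
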